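# Family Floer mirrors without semipositivity or unobstructedness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yuan constructs a non-archimedean SYZ mirror for a Lagrangian torus fibration that is semipositive and has vanishing obstruction ideal. We remove both hypotheses: every Lagrangian torus fibration determines, uniquely up to gauge equivalence, a convergent solution of the master equation in polyvector fields on the uncorrected mirror. This solution always yields a canonical analytic space, and over a convex base it yields a full Landau–Ginzburg mirror. Under Yuan's hypotheses we recover his mirror and show that it carries a canonical volume form.

## 1. Introduction

Let $(X,\omega)$ be a symplectic $2n$-manifold, closed or convex at infinity. Let $\pi:X_0\to B$ be a smooth proper Lagrangian torus fibration on an open subset of $X$, with $B$ connected. The fibres $L_q$ carry their translation-invariant spin structures. Analytic spaces are Berkovich spaces over the Novikov field $\Lambda$, and $U_\Lambda$ is the group of elements of norm one.

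### 1.1 Previous results

Building on work of Fukaya [F1] and Tu [T1] (see also Abouzaid [Ab]), Yuan [Y1, Theorem 1.1] constructs a *mirror triple* $(X^\vee,W,\pi^\vee)$. This is an analytic space with a function $W$ and an affinoid torus fibration $\pi^\vee:X^\vee\to B$. The fibration induces the given integral affine structure, and its classical points over $q$ are $H^1(L_q;U_\Lambda)$. He makes two assumptions.

* **(S)** For a suitable connected open set of almost complex structures, the fibres over any given compact set bound no stable disc of negative Maslov index.
* **(U)** The obstruction ideal of every fibre vanishes.

Without (U), he glues only the zero loci of the obstruction ideals [Y1, Theorem 1.4]. He later showed that (U) propagates from one fibre to all the others [Y2]. Discs of negative index are still excluded in current work, for example [YY].

Auroux [Au] showed that such discs can make the wall-crossing maps violate the cocycle condition. He proposed that the mirror is then described by a solution of a master equation, and conjectured this for log Calabi–Yau varieties near the tropical limit [Au, Conjecture 1.4]. For a single Lagrangian in $\mathbb C^n$, an analogous equation in chains on the loop space is due to Fukaya and Irie [F2, I].

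The construction of a mirror volume form is left open in [Y1, §1.2]. Volume forms have been obtained on closed-string mirrors of symplectic four-manifolds [GV, G].

### 1.2 Notation

Let $V$ be the local system $H^1(L_q;\mathbb R)$. A class $\beta\in H_2(X,L_q)$ has a boundary $\partial\beta\in V^*$, an even Maslov index $\mu(\beta)$, and an area $E_q(\beta)$. The area is affine in $q$ with linear part $\partial\beta$. Let $\Gamma$ be the local system $H_2(X,L_q)$ modulo the classes on which all three vanish.

A *chart* is an open subset of $B$ affinely identified with a convex set. Let $Y\to B$ be the uncorrected mirror, glued by monomial maps from the pieces $Y_U=\mathrm{trop}^{-1}(U)$. A class $\beta$ gives a monomial $z^\beta$ on $Y_U$ whose valuation over $q$ is $E_q(\beta)$. An element $b\in V$ gives a vector field, with $\partial_bz^\beta=\langle\partial\beta,b\rangle z^\beta$.

A submonoid $G\subset\Gamma(U)$ is *admissible on $U$* if, for every $q\in U$, the function $E_q$ is positive on $G\setminus0$ and has finite sublevel sets. Finite sums of admissible monoids are admissible. Every series in $\mathbb R[[G]]$ converges on $Y_U$, since on a polytope $E(\beta)$ is smallest at a vertex.

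Each $v\in V^*$ generates a local flow on $X_0$ by fibrewise translations. Write $\iota_v$ and $L_v$ for the corresponding contraction and Lie derivative. Let $\mathcal A$ be the sheaf on $B$ of translation-invariant real forms on $X_0$.

Let $\mathfrak T$ be the sheaf of sums $\sum w_\beta z^\beta$, with $w_\beta\in\mathcal A$, that are locally supported in $G\setminus0$ for some admissible $G$. Give $az^\beta$ the degree $|a|+\mu(\beta)-1$. Then $\mathfrak T$ is a dg Lie algebra under $d$ and the Schouten bracket, written with the signs of [Au]:
$$[az^\beta,a'z^{\beta'}]=\big(a\wedge\iota_{\partial\beta}a'+(-1)^{|a|}\iota_{\partial\beta'}a\wedge a'\big)z^{\beta+\beta'}.\tag{1}$$

An invariant connection on $X_0$ identifies $\mathcal A$ with $\Omega_B^*\otimes\bigwedge V$. It identifies $d$ with $d_B+\iota_F$, where $F\in\Omega^2(B;V^*)$ is the curvature. The component $w^{i,j}$ of $w\in\mathfrak T$ is thus an $i$-form on $B$ with values in $j$-vector fields on $Y$.

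### 1.3 Results

Choose a smooth family $J=(J_q)_{q\in B}$ of tame almost complex structures, for instance a constant one. In §2 we assemble the disc counts into a *family Fukaya algebra* $m$ on $\mathcal A$. Its curvature $m_0=\sum m_{0,\beta}z^\beta$ lies in $\mathfrak T^1(B)$.

**Theorem A.** *For every $(X,\omega,\pi)$ there is $\mathbb W\in\mathfrak T^1(B)$ with the following properties.*

1. *It solves the master equation $d\mathbb W+\frac12[\mathbb W,\mathbb W]=0$.*
2. *The algebra $m$ is gauge equivalent to the Kontsevich quantization $\mathcal U_*\mathbb W$. This determines $\mathbb W$ up to gauge equivalence.*
3. *$\mathbb W-m_0$ is at least quadratic in the positive-energy operations of $m$.*
4. *The gauge class of $\mathbb W$ is independent of $J$ and of all other choices.*

Put $W_q=\mathbb W^{0,0}(q)$ and $Q_q=\mathbb W^{0,2}(q)$. These are a function and a bivector field on $Y_U$, for a chart $U$ around $q$. Call $J$ *semipositive* if no $L_q$ bounds a stable $J_q$-holomorphic disc of negative index. Assumption (S) provides such a family (§7).

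**Theorem B.**

(a) *Short paths from $q$ to $q'$ induce isomorphisms $(Y_U,W_q)\cong(Y_U,W_{q'})$ over $U$. The subspaces $\{dW_q=0,\ Q_q=0\}$ glue to an analytic space $Z\to B$ with a function $W$. Up to isomorphism, $(Z,W)$ is independent of all choices.*

(b) *If $J$ is semipositive, then $Q_q$ is a Poisson structure with Casimir $W_q$, and these isomorphisms are Poisson maps. The larger subspaces $\{Q_q=0\}$ then glue. The result is invariant under homotopies of $J$ through semipositive families.*

(c) *There is a mirror triple, locally isomorphic to $(Y_U,W_q)$, in each of the following cases.*

* *(i) $B$ is a convex domain in $\mathbb R^n$. No hypothesis on discs is needed. Over every relatively compact open set, the triple is independent of all choices.*
* *(ii) For one $q$, we have $Q_q=0$ and $W_q$ is constant. Discs of negative index are allowed, and the triple is independent of all choices.*
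* *(iii) $J$ is semipositive and $Q_q=0$ for one $q$. The latter condition is automatic if $n=2$ and $W_q$ is nonconstant.*

Case (i) covers, for example, the integrable systems obtained from toric degenerations [HK], with no Fano or nef condition. In case (ii), the condition on $W_q$ holds whenever no disc has positive index, or no class has index 2.

**Theorem C.** *Let $J$ be semipositive. Then $Q_q=0$ if and only if (U) holds. Suppose this is the case.*

1. *For constant $J$, the triple of B(c)(iii) agrees with Yuan's over each compact domain.*
2. *If $B$ is oriented, then $X^\vee$ carries a canonical nowhere vanishing analytic $n$-form. In each chart it has the form $(1+f)\,d\log y_1\wedge\dots\wedge d\log y_n$ with $|f|<1$. It is preserved by the isomorphisms of B(b) between the mirrors defined by different choices.*

**Scope.** We quote the virtual foundations used in [Y1] as Theorem 2.1 and do not reprove them. Theorem A proves the master equation for every fibration, but for a corrected curvature. Auroux's conjecture also predicts that, near the tropical limit, the solution is literally the curvature of some model and has only components of type $(i,i)$. We do not prove this. When $Q\neq0$, we do not claim that $\{Q=0\}$ equals Yuan's obstruction locus.

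**Method.** The main step is to show that Kontsevich's formality morphism for an exterior algebra respects the divisor axiom. It therefore passes from formal power series to functions on the torus. The use of formality for Fukaya algebras on an exterior algebra goes back to Seidel [S]. Fukaya algebras linear over forms on the base appear in [T2, Au], and dg Lie algebras like $\mathfrak T$ appear in [CLM, Au].

## 2. The family Fukaya algebra

### 2.1 The Floer-theoretic input

Let $q:M\to B$ be a smooth map from a manifold with corners. Let $\mathcal A_M\subset\Omega^*(q^*X_0)$ be the invariant forms. A *family algebra* on either complex is a system of operations $m_{k,\beta}$ of degree $2-k-\mu(\beta)$ that satisfies the $A_\infty$ relations, with the signs of [Y1], and the following conditions.

* **(F1)** $m_{1,0}=d$, $m_{2,0}(x,y)=(-1)^{|x|}x\wedge y$, and all other $m_{k,0}$ vanish.
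* **(F2)** For $\beta\ne0$, $m_{k,\beta}$ is $\Omega^*(M)$-multilinear with Koszul signs, and it vanishes if an argument is $1$.
* **(F3)** (Divisor axiom.) For $\beta\neq0$ and a closed 1-form $b$,
$$\textstyle\sum_i m_{k+1,\beta}(x_1,\dots,x_i,b,x_{i+1},\dots,x_k)=\langle\partial\beta,b\rangle\, m_{k,\beta}(x_1,\dots,x_k).$$
* **(F4)** Near each $x\in M$, the classes that occur lie in a monoid admissible near $q(x)$.

Call a family $(q_s,J_s)_{s\in S}$ *small* if there are a chart $U$ containing all $q_s$, a point $o\in U$, and a smooth family of compactly supported diffeomorphisms $\psi_q$ of $X$, for $q\in U$, such that
$$\psi_o=\mathrm{id},\qquad\psi_q(L_o)=L_q,\qquad \psi_q^*\omega\text{ tames }\psi_{q_s}^*J_s\quad(q\in U,\ s\in S).$$
Every smooth family is locally small. Indeed, one can cut off the translations in action-angle coordinates, and taming is an open condition.

**Theorem 2.1** (Fukaya; Fukaya–Oh–Ohta–Ono). *Let $(q_s,J_s)$ be a small family parametrized by a simplex $\Delta$.*

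1. *A choice of virtual perturbations for the stable $J_s$-holomorphic discs on $L_{q_s}$ defines a family algebra $\check m$ on $\Omega^*(q^*X_0)$. It is supported in the monoid generated by the classes of these discs.*
2. *Compatible algebras obtained in this way on the faces of $\Delta$ extend to such an algebra on $\Delta$.*
3. *For $\dim\Delta\le1$, the choices can be made cyclically symmetric, extending given cyclically symmetric choices at the vertices.*

The maps $\psi_{q_s}$ identify these moduli spaces with those of the fixed Lagrangian $L_o$ for the tame family $\psi_{q_s}^*J_s$. This is Fukaya's trick [Y1, §3.3]. Parts 1 and 2 are then the first theorem of [Y1, §2.5], which is stated there for parameter spaces of any dimension and rests on [FOOO, Chapters 21–22] and [F1]. Part 3 is in [F1, §§11–14], for the same perturbations that give (F3). Admissibility of the monoid follows from Gromov compactness for the forms $\psi_q^*\omega$.

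As in [Y1], we suppress the collars along the faces. The operations do not depend on a local orientation of the fibres, since reversing it reverses both the source and the target of the evaluation map.

We always make cyclic choices on vertices and edges; this is used only for the volume form. Write $\int$ for fibre integration. Pairing with $1$, cyclicity and (F2) give
$$\textstyle\int\check m_{k,\beta}(x_1,\dots,x_k)=0\qquad(k\ge1,\ \beta\ne0,\ \dim\Delta\le1).\tag{2}$$

### 2.2 Passing to invariant forms

Fix a smooth family of translation-invariant metrics on the fibres.

**Lemma 2.2.** *Homological perturbation turns $\check m$ into a family algebra $m$ on $\mathcal A_\Delta$. The construction commutes with restriction to faces and preserves (2).*

*Proof.* Let $\mathrm{av}$ be averaging over the fibres. In a flat basis of $V^*$, put $\mathsf D=\sum g^{ij}\iota_iL_j$. Then $\mathsf D^2=0$ and
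$$\square:=d\mathsf D+\mathsf Dd=\sum g^{ij}L_iL_j+\sum dg^{ij}\wedge\iota_iL_j .$$
The first sum is the fibrewise Laplacian. The second is nilpotent and commutes with it. So $\square$ is invertible on $\ker\mathrm{av}$.

The operator $H=-\mathsf D\square^{-1}(1-\mathrm{av})$ is $\Omega^*(\Delta)$-linear and commutes with restriction to faces. It satisfies
$$dH+Hd=\mathrm{av}-1,\qquad H^2=H\,\mathrm{av}=\mathrm{av}\,H=0.\tag{3}$$
Define $m$ by the usual sum over trees [Y1, §2.3]. The vertices carry operations $\check m_{k,\beta}$ with $(k,\beta)\ne(1,0)$, the inner edges carry $H$, and the root carries $\mathrm{av}$. Multilinearity and (F4) are immediate. Property (F1) holds because invariant forms are closed under products and are killed by $H$.

Consider a tree of nonzero total class. A leaf $1$ either kills a vertex of positive energy, or enters a wedge vertex and produces one of the zero compositions in (3). This gives (F2).

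Next insert a closed invariant 1-form $b$ as an extra leaf. The trees in which it enters a wedge vertex cancel in pairs, because $m_{2,0}(b,x)+m_{2,0}(x,b)=0$. The insertions at a vertex of class $\beta'$ sum to multiplication by $\langle\partial\beta',b\rangle$. This gives (F3).

Finally, consider a tree contributing to (2). If its top vertex has positive energy, apply (2) for $\check m$. Otherwise its output is, up to sign, the average of $\mathsf Dx\wedge y$, where $y$ is invariant or lies in $\operatorname{im}\mathsf D$. Then $\int\mathsf Dx\wedge y=\pm\int x\wedge\mathsf Dy=0$. ∎

### 2.3 Globalization

**Proposition 2.3.** *These algebras assemble to a family algebra $m$ on $\mathcal A_B$. The algebras given by any two sets of choices are the ends of a family algebra on $\mathcal A_{B\times[0,1]}$. For semipositive families and homotopies, only classes with $\mu\ge0$ occur.*

*Proof.* Choose a locally finite cover of $B$ by relatively compact charts $O_i$. Take it so fine that, for every simplex $\sigma$ of its nerve, the closure of $\bigcup_{i\in\sigma}O_i$ lies in a chart over which $(q,J_q)$ is small. Choose $q_i\in O_i$, and map $\sigma$ affinely to $B$ by $i\mapsto q_i$. By Theorem 2.1, induction on dimension and Lemma 2.2, we obtain compatible family algebras on all the $\mathcal A_\sigma$.

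A partition of unity subordinate to the cover gives a map $\chi$ from $B$ to the nerve. Locally $\chi$ is a smooth map into one simplex. Since $\mathcal A_\sigma$ is free of finite rank over $\Omega^*(\sigma)$, the positive-energy operations are matrices of forms. They can therefore be pulled back by $\chi$.

This gives a family algebra for the torus bundle $r^*X_0$, where $r(q)=\sum\chi_i(q)q_i$. Parallel transport along the segment from $q$ to $r(q)$, for an invariant connection, identifies this bundle with $X_0$ and preserves invariant forms. The monoid of $\sigma$ is admissible on a chart containing this segment, so (F4) holds.

Given two sets of choices, join the families $J$ by a homotopy that is constant for $t\le\frac13$ and for $t\ge\frac23$. Cover $B\times[0,1]$ by the sets $O_i^0\times[0,\frac14)$ and $O_j^1\times(\frac34,1]$, with marked points on the ends, and by additional charts away from the ends. By local finiteness, the smallness condition persists if the additional charts are fine enough. The two original nerves are disjoint subcomplexes of the new nerve. Extend the metrics, connections and partitions of unity, and repeat the construction using Theorem 2.1(2). ∎

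## 3. Formality with the divisor axiom

In §§3.1–3.2, $V$ is a fixed vector space in degree 1 and $A=\bigwedge V$. Let $\mathfrak g$ be the dg Lie algebra of normalized Hochschild cochains of $A$. We take the product over all arities $k\geq 0$, with the Gerstenhaber bracket and $\delta=[m_{2,0},\cdot\,]$.

For $b\in V$, the cochain $[\phi,b]$ is the sum of all insertions of $b$ in $\phi$. So the divisor axiom defines the subcomplexes
$$\mathfrak g^\alpha=\{\phi:[\phi,b]=\langle\alpha,b\rangle\phi\text{ for all }b\in V\},\qquad\alpha\in V^*.$$
The Jacobi identity gives $[\mathfrak g^\alpha,\mathfrak g^{\alpha'}]\subset\mathfrak g^{\alpha+\alpha'}$.

The polyvector fields of the graded algebra $A$ form $\mathfrak t=(A\otimes\widehat{\mathrm{Sym}}\,V^*)[1]$, where $v\in V^*$ stands for the derivation $\iota_v$. On $\mathfrak t$, the operator $[\,\cdot\,,b]$ differentiates the second factor. The corresponding eigenspaces are therefore $\mathfrak t^\alpha=Ae^\alpha$.

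Let $i:\mathfrak t\to\mathfrak g$ be the Hochschild–Kostant–Rosenberg map. It sends $a\otimes f$ to the cup product $a\cup\mathrm{sym}(f)$, where $\mathrm{sym}$ replaces each monomial by the symmetrized cup product of the corresponding $\iota_v$. Let $p:\mathfrak g^\alpha\to\mathfrak t^\alpha$ send $\phi$ to $\phi_0e^\alpha$, where $\phi_0$ is the component of arity zero.

The components of $i(ae^\alpha)$ in arities 0 and 1 are $a$ and $a\wedge\iota_\alpha$. Hence the bracket $p[i(\cdot),i(\cdot)]$ on $\bigoplus\mathfrak t^\alpha$ is given by formula (1).

### 3.1 A contraction

**Lemma 3.1.** *There are operators $h$ of degree $-1$ on the spaces $\mathfrak g^\alpha$ with*
$$pi=1,\qquad \delta h+h\delta=1-ip,\qquad h^2=hi=ph=0.\tag{4}$$
*The family $(i,p,h)$ is $GL(V)$-equivariant, and it commutes in the graded sense with $[\iota_v,\cdot\,]$ for every $v\in V^*$.*

*Proof.* Every endomorphism of $A$ is uniquely a sum $\sum a_S\iota_S$, where $\iota_S$ runs over the products of basis contractions. So the cup product identifies the Hochschild complex with $A\otimes\widehat C$. Here $C$ is the tensor algebra on the $\iota_S$ with $S\ne\emptyset$, and we complete with respect to *weight*, the total number of contractions.

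The differential acts on the factor $C$, which is the cobar construction of an exterior coalgebra. Thus $\mathrm{sym}:\mathrm{Sym}\,V^*\to C$ is a quasi-isomorphism in each weight. The operator $[\iota_v,\cdot\,]$ acts only on the factor $A$. The operators $\eth_b=[\,\cdot\,,b]$ act only on $C$. They are commuting derivations, they commute with $\delta$, and $\eth_b\iota_v=\langle v,b\rangle$.

Let $N\subset C$ be the joint kernel of the $\eth_b$. We claim that the chain map
$$\mathrm{Sym}\,V^*\otimes N\to C,\qquad f\otimes c\mapsto\mathrm{sym}(f)\cup c$$
is bijective. Use multi-indices $\nu$ for dual bases of $V$ and $V^*$.

* If $\sum\mathrm{sym}(v^\nu)\cup c_\nu=0$ with $c_\nu\in N$, apply $\eth^\nu$ with $|\nu|$ maximal to get $c_\nu=0$. This proves injectivity.
* Suppose all derivatives of $c$ of order greater than $k$ vanish. Then $c_\nu=\eth^\nu c/\nu!$ lies in $N$ for $|\nu|=k$, and subtracting $\sum\mathrm{sym}(v^\nu)\cup c_\nu$ from $c$ lowers $k$. This proves surjectivity.

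It follows that the cohomology of $N$ is $\mathbb R$, in weight zero. Each weight space is a finite-dimensional rational representation of $GL(V)$. By complete reducibility, there is an equivariant weight-preserving contraction $h_N$ of $N$ onto $\mathbb R$ with $h_N^2=0$.

The cup exponential $e^{\iota_\alpha}$ is an invertible cocycle, and $\eth_be^{\iota_\alpha}=\langle\alpha,b\rangle e^{\iota_\alpha}$. Hence $\mathfrak g^\alpha=A\cup e^{\iota_\alpha}\cup\widehat N$. The formula
$$h(a\cup e^{\iota_\alpha}\cup c)=(-1)^{|a|}a\cup e^{\iota_\alpha}\cup h_Nc$$
has all the stated properties. ∎

### 3.2 Kontsevich's morphism

We use the formality theorem [K] in the graded form proved in [CF, §4 and Appendix]. It gives a $GL(V)$-equivariant $L_\infty$ morphism $\mathcal U=(\mathcal U_r)_{r\ge1}$ from the polyvector fields of $A$ to its Hochschild cochains, with $\mathcal U_1=i$.

The arity $k$ part of $\mathcal U_r(\gamma_1,\dots,\gamma_r)$ is a finite sum over graphs without loops. Each graph has $r$ aerial vertices carrying the $\gamma_j$, $k$ ground vertices carrying the arguments, and $2r+k-2$ edges. Each edge starts at an aerial vertex, uses one derivation of the polyvector there, and differentiates its target. The coefficient of the graph is the integral of a product of 1-forms, one for each edge, over a configuration space $C_{r,k}$ of dimension $2r+k-2$. The form of an edge depends only on its endpoints.

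Only finitely many monomials contribute to each arity, so $\mathcal U$ extends to the completion $\mathfrak t$.

**Lemma 3.2.** *The maps $\mathcal U_r$ take values in normalized cochains and are equivariant for the adjoint actions of $V$ and $V^*$. In particular,*
$$\mathcal U_r(\mathfrak t^{\alpha_1},\dots,\mathfrak t^{\alpha_r})\subset\mathfrak g^{\alpha_1+\dots+\alpha_r}.$$

*Proof.* If an argument is $1$, only graphs with no edge at that ground vertex contribute. The integrand is then pulled back from $C_{r,k-1}$, and it vanishes for dimension reasons.

Let $\xi\in V\oplus V^*$, so that $\xi$ is a linear function or a constant vector field. A vertex carrying $\xi$ meets at most one edge. If $r\ge2$, at least $2r+k-3$ of the edge forms are therefore pulled back from $C_{r-1,k}$, which has dimension $2r+k-4$. Hence $\mathcal U_r(\xi,\dots)=0$ for $r\ge2$.

The $L_\infty$ relation for $(\xi,\gamma_1,\dots,\gamma_r)$ now reduces to
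$$[i\xi,\mathcal U_r(\gamma_1,\dots,\gamma_r)]=\sum_j\pm\,\mathcal U_r(\gamma_1,\dots,[\xi,\gamma_j],\dots,\gamma_r),$$
with Koszul signs. Taking $\xi\in V$ gives the last assertion. ∎

### 3.3 A normal form

For an $L_\infty$ morphism $\mathcal U$, write $\mathcal U_*w=\sum_r\mathcal U_r(w,\dots,w)/r!$. In a dg Lie algebra with differential $D$, the gauge action is
$$e^\lambda*x=e^{\operatorname{ad}\lambda}x-\frac{e^{\operatorname{ad}\lambda}-1}{\operatorname{ad}\lambda}D\lambda .$$
The next lemma is a version of the Kuranishi slice argument. Its uniqueness statement is what will let us glue.

**Lemma 3.3.** *Let $\mathfrak a$ and $\mathfrak b$ be dg Lie algebras with complete multiplicative filtrations, equal to their first steps $\mathrm{Fil}^1$. Let $\mathcal U:\mathfrak a\to\mathfrak b$ be a filtered $L_\infty$ morphism. Suppose $i=\mathcal U_1$ is part of a filtered contraction $(i,p,h)$ as in (4).*

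*Then every Maurer–Cartan element $m\in\mathfrak b^1$ is uniquely of the form $e^\lambda*\mathcal U_*w$ with $w\in\mathfrak a^1$ and $\lambda\in h(\mathfrak b^1)$. The element $w$ is Maurer–Cartan.*

*Proof.* Write $e^\lambda*\mathcal U_*w=iw-D\lambda+\mathcal N(w,\lambda)$, where $\mathcal N$ is at least quadratic. Put $\varepsilon=m-e^\lambda*\mathcal U_*w$. For $\lambda\in\operatorname{im}h$, the conditions $p\varepsilon=h\varepsilon=0$ read
$$w=p\big(m-\mathcal N(w,\lambda)\big),\qquad\lambda=-h\big(m-\mathcal N(w,\lambda)\big).\tag{5}$$
By completeness, iteration gives exactly one solution of (5).

Put $\mathcal F(x)=Dx+\frac12[x,x]$. We have the standard identity
$$\mathcal F(e^\lambda*\mathcal U_*w)=e^{\operatorname{ad}\lambda}\sum_{r\ge0}\tfrac1{r!}\,\mathcal U_{r+1}(\mathcal F(w),w,\dots,w).$$
Suppose $\varepsilon$ and $\mathcal F(w)$ lie in $\mathrm{Fil}^k$. Then
$$0=\mathcal F(m)\equiv D\varepsilon+i\mathcal F(w)\pmod{\mathrm{Fil}^{k+1}}.$$
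Applying $p$ gives $\mathcal F(w)\in\mathrm{Fil}^{k+1}$. Hence $\varepsilon=hD\varepsilon\in\mathrm{Fil}^{k+1}$. By induction, both $\varepsilon$ and $\mathcal F(w)$ vanish. ∎

## 4. Proof of Theorem A

Let $M$ be $B$ or $B\times[0,1]$, and use a connection to write $\mathcal A_M=\Omega_M^*\otimes A$. Let $\mathfrak G$ be the sheaf of sums $\sum\phi_\beta z^\beta$ with $\phi_\beta\in\Omega^*_M\widehat\otimes\,\mathfrak g^{\partial\beta}$, subject to the same support condition as $\mathfrak T$. Its differential is
$$D=[m_{1,0}+m_{2,0},\cdot\,]=d_M+[\iota_F,\cdot\,]+\delta .$$

Locally, the connection form attached to $b\in V$ is a closed invariant form plus a form from the base. By (F2), the positive-energy operations vanish when an argument comes from the base. So (F3) says exactly that $(m_{k,\beta})_k\in\Omega_M^*\widehat\otimes\,\mathfrak g^{\partial\beta}$. Thus family algebras on $\mathcal A_M$ are the same as Maurer–Cartan elements of $\mathfrak G(M)$.

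Extend $\mathcal U$, $p$ and $h$ linearly over $\Omega_M^*$, keeping track of the labels $\beta$. They are globally defined by $GL(V)$-equivariance. By Lemmas 3.1 and 3.2, they commute with $d_M+[\iota_F,\cdot\,]$. They therefore give an $L_\infty$ morphism $\mathfrak T\to\mathfrak G$ and a contraction for the total differentials.

On an open set where $m$ is supported in one admissible monoid, filter by area at a fixed point and apply Lemma 3.3. By uniqueness, the result is unchanged if we shrink the open set or enlarge the monoid. The local solutions therefore glue to global sections $\mathbb W$ and $\lambda$ with
$$m=e^\lambda*\mathcal U_*\mathbb W.\tag{6}$$
This proves part 1 and the first half of part 2. Part 3 follows from (5), since $pm=m_0$. Note also that if $m$ involves only classes with $\mu\ge0$, then so do $\mathbb W$ and $\lambda$.

Call a solution of the master equation over $B\times[0,1]$ a *concordance*. If we write it as $w_t+dt\,\xi_t$, then $\dot w_t=d\xi_t+[w_t,\xi_t]$. Locally on $B$, one admissible monoid serves for all $t$. Integrating $\xi_t$ order by order then shows that $w_0$ and $w_1$ are gauge equivalent.

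The normal form commutes with restriction to the ends. So Proposition 2.3 proves part 4.

Finally, suppose that also $m=e^{\lambda'}*\mathcal U_*\mathbb W'$ for a solution $\mathbb W'$. The normal form of $e^{t\lambda'}*\mathcal U_*\mathbb W'\in\mathfrak G(B\times[0,1])$ is a concordance from $\mathbb W'$ to $\mathbb W$. This completes part 2. ∎

## 5. Gluing analytic spaces

Let $w$ be a solution of the master equation over a parameter manifold $M$. Put $W=w^{0,0}$, $Q=w^{0,2}$, $\Phi=w^{1,1}$ and $\nabla=d_M+[\Phi,\cdot\,]$. The component $w^{i,j}$ involves only classes of index $2-i-j$, so $i+j$ is even. Sorting the master equation by type gives
$$[W,Q]=0,\qquad\tfrac12[Q,Q]=-[W,w^{0,4}],\tag{7}$$
$$\nabla W=0,\qquad\nabla Q=-[W,w^{1,3}],\tag{8}$$
$$d_M\Phi+\tfrac12[\Phi,\Phi]=-[W,w^{2,2}]-[Q,w^{2,0}]-\iota_FQ.\tag{9}$$
If only classes with $\mu\ge0$ occur, then $w^{0,4}=w^{1,3}=w^{2,2}=0$. We call this the semipositive case.

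Suppose that, over a connected region $P\subset M$, the solution is supported in a monoid $G$ admissible on $U$. Parallel transport for $\nabla$ along a path in $P$ is defined order by order in $\beta$. It has the form
$$y^\alpha\mapsto y^\alpha\exp\langle\alpha,u\rangle,\qquad u=\sum_{\beta\in G\setminus0}u_\beta z^\beta,\quad u_\beta\in V.\tag{10}$$
Its inverse has the same form. Since $u$ converges and $|u|<1$, this is an automorphism of $Y_U$ over $U$.

For $x\in P$, let $I_x\subset\mathbb R[[G]]$ be the ideal generated by the $\partial_bW_x$ and the coefficients of $Q_x$. Let $I'_x$ be generated by the coefficients of $Q_x$ alone.

**Lemma 5.1.** *Transport from $x$ to $x'$ carries $W_x$ to $W_{x'}$ and $I_x$ to $I_{x'}$. The induced isomorphism of zero loci in $Y_U$ depends only on the homotopy class of the path in $P$. In the semipositive case, transport carries $Q_x$ to $Q_{x'}$, and the same statements hold for $I'$.*

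*Proof.* The Jacobian of (10) is invertible over $\mathbb R[[G]]$. So the definitions of $I$ and $I'$ are equivariant under these automorphisms, and we may use them to change gauge.

Along a path, choose the gauge in which $\Phi=0$. By (8), $W$ is constant and $Q$ changes by $-[W,\int w^{1,3}]$. The coefficients of this bivector lie in the ideal of the $\partial_bW$, and they vanish in the semipositive case. This proves the assertions about a single path.

For a homotopy of paths, pull back to the square with coordinates $(s,t)$. Choose the gauge in which $\Phi=\phi\,ds$ and $\phi|_{t=0}=0$. By (8), $W$ is constant and $Q=Q_{(0,0)}+[W,\eta(s,t)]$ for a smooth family $\eta$ of trivectors.

Let $f_a$ be the generators of $I_{(0,0)}$, or of $I'_{(0,0)}$ in the semipositive case. Equation (9) expresses $\partial_t\phi$ as a combination of the $f_a$. Integrating gives $\phi=\sum f_a\xi_a(s,t)$, where the $\xi_a$ are smooth families of vector fields over $\mathbb R[[G]]$.

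Transport is trivial along three sides of the square. Along the fourth side it is a sum of iterated integrals of $\phi$. Each term other than the identity begins with a factor $f_a$. So the holonomy sends $y^\alpha$ into $y^\alpha\big(1+\sum f_a\mathbb R[[G]]\big)$, and it induces the identity on the zero locus. ∎

**Proof of Theorem B, except (c)(i).** Take $P=U$ to be a sufficiently small chart of $B$. Lemma 5.1 identifies the zero loci of the $I_q$ in $Y_U$, for $q\in U$, by a transitive system of isomorphisms preserving $W$. Call the common space $Z_U$.

For $U'\subset U$ there is a canonical isomorphism $Z_{U'}\cong Z_U|_{U'}$, and these isomorphisms are transitive. Hence the $Z_U$ glue. Given a concordance, the same argument with $P=U\times[0,1]$ gives compatible isomorphisms between the spaces at its two ends. This proves (a). Using $I'$ and (7) proves (b).

In cases (c)(ii) and (c)(iii), the ideal $I$, respectively $I'$, vanishes at one point. By Lemma 5.1 it vanishes everywhere, so the whole charts $Y_U$ glue. The maps (10) preserve the valuations of all monomials. The result is therefore a mirror triple.

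If $n=2$, then $[W,Q]=0$ says that $Q^{12}\,\partial_bW=0$ for all $b$. The functions on $Y_U$ form an integral domain, so $Q=0$ unless $W$ is constant. ∎

**Remark 5.2.** The space $Z$ has the expected Floer-theoretic meaning when $\mathbb W^{0,j}(q)=0$ for all $j\ge2$. In that case no edge in a graph for $\mathcal U_*W_q$ can end at an aerial vertex. So $2r+k-2\le rk$, which forces $r=1$ when $k\le1$. At a local system $y$, the algebra $\mathcal U_*W_q$ therefore has curvature $W_q(y)\cdot1$ and differential $\iota_{dW_q(y)}$. By (6), $(L_q,y)$ has a weak bounding cochain whose Floer cohomology is nonzero exactly when $y\in Z$.

## 6. Convex bases

We prove Theorem B(c)(i). Since $B$ is contractible, we may trivialize the torus bundle and take $F=0$.

Let $K\subset B$ be a compact rational convex polytope with nonempty interior. For a sum $w=\sum w_\beta z^\beta$ of invariant forms over $K$, put
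$$v_\beta=\inf\{E_q(\beta):q\in K,\ w_\beta(q)\ne0\}.$$
Fix $\epsilon>0$. Let $\mathfrak T_K$ consist of the sums for which $v_\beta\ge\epsilon(1+|\partial\beta|)$ for all $\beta$, and only finitely many $v_\beta$ lie below any given bound.

The quantity $v$ is superadditive under brackets and is not decreased by $d$. So $\mathfrak T_K$ is a complete filtered dg Lie algebra, with $\mathrm{Fil}^k$ defined by requiring $v_\beta\ge k\epsilon$ for all $\beta$.

Every section of $\mathfrak T$ restricts to an element of $\mathfrak T_K$ for small $\epsilon$. This follows from compactness and admissibility, because an affine function that is positive on a ball of radius $c$ is at least $c$ times its slope at the centre.

Conversely, consider an element of $\mathfrak T_K$ on a chart in $K$ of diameter less than $\epsilon/2$. Every class that occurs there has $E(\beta)\ge v_\beta/2$ throughout the chart. So elements of $\mathfrak T_K$ are sections of $\mathfrak T$ over $\operatorname{int}K$.

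Let $\mathfrak C_K\subset\mathfrak T_K$ be the subalgebra with constant coefficients $w_\beta\in\bigwedge V$. For its nonzero terms, $v_\beta=\min_KE(\beta)$. Its elements therefore converge on all of $Y_K$ and have norm less than 1.

For each $\beta$, choose a point $c_\beta\in K$ where $E(\beta)$ is smallest. On the $\beta$-component, let $p$ be evaluation at $c_\beta$. Let $h$ be the radial homotopy operator of the Poincaré lemma, centred at $c_\beta$.

If $hw_\beta(q)\ne0$, then $w_\beta$ is nonzero somewhere on the segment $[c_\beta,q]$. On that segment $E(\beta)\le E_q(\beta)$. Thus $h$ does not decrease $v_\beta$, and neither does $p$. We obtain a filtered contraction onto $\mathfrak C_K$.

Apply Lemma 3.3 to the inclusion $\mathfrak C_K\subset\mathfrak T_K$. It gives
$$\mathbb W|_K=e^\lambda*w_K,\qquad w_K\in\mathfrak C_K .$$
The function $W_K=w_K^{0,0}$ is defined on all of $Y_K$. Taking components of type $(0,0)$ gives $W_q=\exp(\operatorname{ad}\lambda^{0,1}(q))\,W_K$. So $(Y_K,W_K)$ is locally isomorphic to $(Y_U,W_q)$.

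Now consider a concordance over $K\times[0,1]$. Trivializations at the two ends extend over it, since $K$ is contractible and the torus is connected. Apply the same contraction, linearly over $\Omega^*([0,1])$. The result is a concordance that is constant along $K$. By (8), its transport is an automorphism of $Y_K$ over $K$ that matches the functions at the two ends. Gauge equivalent solutions are concordant, and a constant solution is its own normal form. Hence $(Y_K,W_K)$ is independent of all choices up to isomorphism over $K$.

In particular, for $K\subset K'$ the pair $(Y_K,W_K)$ is isomorphic to the restriction of $(Y_{K'},W_{K'})$. Exhaust $B$ by polytopes $K_j\subset\operatorname{int}K_{j+1}$. The union of the spaces $Y_{\operatorname{int}K_j}$ along the resulting open embeddings is the required mirror triple. ∎

## 7. The semipositive case: proof of Theorem C

We first check that (S) provides a semipositive family. Precisely, (S) says that for each compact $K$, the set $\mathfrak J_K$ of structures semipositive over $K$ is nonempty, open and connected. Let $f:B\to[0,\infty)$ be smooth and proper. Choose a smooth path $J^s$ that lies in $\mathfrak J_{\{f\le j+1\}}$ for $s\in[j,j+1]$, and put $J_q=J^{f(q)}$. Over a compact set, increasing $s$ deforms this family through semipositive families to a constant one.

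### 7.1 Comparison with Yuan's mirror

**Lemma 7.1.** *Let $m$ be a family algebra on $\mathcal A_M$, with $M$ connected, that involves only classes with $\mu\ge0$. If $\mathfrak o=m_0^{0,2}$ vanishes at one point, then it vanishes everywhere, and $m_0$ itself solves the master equation.*

*Proof.* Write $m_0=a+\mathfrak o$, so that $a$ has fibre degree at most 1. By (F2) and (F3), $m_{1,\beta}(a)=m_{0,\beta}\wedge\iota_{\partial\beta}a$. The first $A_\infty$ relation is therefore
$$dm_0+\sum_{\beta\ne0}z^\beta\big(m_{0,\beta}\wedge\iota_{\partial\beta}a+m_{1,\beta}(\mathfrak o)\big)=0 .$$
Along any path, its $(1,2)$-component is a homogeneous linear differential equation for $\mathfrak o$. So vanishing of $\mathfrak o$ propagates, order by order. When $\mathfrak o=0$, the displayed relation is the master equation, by (1). ∎

At a vertex of the nerve, $m$ is Yuan's minimal model for a flat metric. There $m_0^{0,0}$ is his superpotential, and the coefficients of $\mathfrak o$ generate his obstruction ideal.

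Apply Lemma 7.1 on the simplices of the nerve, and to the family $\tilde m=e^{t\lambda}*\mathcal U_*\mathbb W$ on $B\times[0,1]$. It shows that (U) is equivalent to the vanishing of $(p\,\mathcal U_*\mathbb W)^{0,2}$ at one point. This component has Maslov index zero, so it is $Q$ plus terms at least quadratic in $Q$. By considering the terms of least area, it vanishes exactly when $Q$ does. This proves the first assertion of Theorem C.

Assume from now on that $Q=0$. Then $p\tilde m$ is a concordance from $p\,\mathcal U_*\mathbb W$ to $m_0$. Since $\mathbb W$ has fibre degree at most 1, the term $p\,\mathcal U_r(\mathbb W,\dots,\mathbb W)$ has fibre degree at most $2-r$. For $r\ge2$, the only possible contribution is $p\,\mathcal U_2(\Phi,\Phi)$, which has type $(2,0)$. So $p\,\mathcal U_*\mathbb W$ and $\mathbb W$ have the same $W$ and $\Phi$. By §5, our mirror is isomorphic to the one defined by $m_0$.

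The solution $m_0$ is pulled back from the nerve, and $\nabla$ is flat on each simplex by (9). For $q\in O_i$, transport from $\chi(q)$ to the vertex $i$. This presents the mirror as the vertex charts $Y_{O_i}$, glued by transport along the edges.

Take the $O_i$ to be slight enlargements of Yuan's polyhedra, and use flat metrics and equivariant maps $\psi_q$. On an edge, his contraction [Y1, §3.1] is then the contraction of Lemma 2.2. Indeed, both use inclusion and averaging, and both homotopies satisfy (3) and $H\mathsf D=0$. Their difference $\tau$ anticommutes with $d$, so $\tau\square=-d\tau\mathsf D=0$. As $\tau$ also kills invariant forms, $\tau=0$.

Write the algebra on the edge as $m^t+dt\,c^t$, omitting the derivative along the base. Let $\mathfrak C^{[0,t]}$ be the $A_\infty$ morphism that Yuan associates with it. It satisfies $\frac d{dt}\mathfrak C^{[0,t]}=-c^t\diamond\mathfrak C^{[0,t]}$ [Y1, §2.4]. In logarithmic coordinates, his transition map sends $b$ to $b_1$, where $b_t=\mathfrak C^{[0,t]}_*(b)$ [Y1, §4.3]. The divisor axiom gives
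$$\dot b_t=-\sum_\beta T^{E(\beta)}e^{\langle\partial\beta,b_t\rangle}c^t_{0,\beta}.$$
This is transport for $\nabla_{\partial_t}=\partial_t-\partial_{c_0^t}$. So the charts, superpotentials and gluing maps are Yuan's, which proves C(1).

### 7.2 The volume form

The idea is the usual one for Calabi–Yau categories: multiply $n$ tangent vectors, viewed as Floer classes of degree one, and take the trace.

Work on an edge, and keep only the classes of index zero. Since all indices are nonnegative, the result is still a family algebra. It is defined over $R=\mathbb R[[G\cap\ker\mu]]$. We again write it as $m^t+dt\,c^t$, and we drop the superscript $t$. Thus $m_0=0$.

By the divisor axiom, $m_1(b)=\partial_bm_0=0$ for $b\in V$. The operator $m_1$ is a derivation of $m_2$. Iterated products of elements of $V$, together with $1$, span $A\otimes R$, because they do so modulo the maximal ideal. Hence $m_1=0$.

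It follows that $x\cdot y=(-1)^{|x|}m_2(x,y)$ is associative. Moreover,
$$m_2(b,b')+m_2(b',b)=\partial_bm_1(b')=0 .$$
We can therefore define an alternating $R$-multilinear form on vector fields $\xi_j\in V\otimes R$ by
$$\Theta_t(\xi_1,\dots,\xi_n)=\int\xi_1\cdot\xi_2\cdots\xi_n .$$
Modulo the maximal ideal it is $d\log y_1\wedge\dots\wedge d\log y_n$. So $\Theta_t$ is an analytic volume form of the stated shape. At each endpoint it depends only on the algebra at that vertex.

The $dt$-component of the $A_\infty$ relation is $\dot m=[m,c]$. Using $m_0=m_1=0$ and the divisor axiom, its part of arity two reads
$$\dot m_2(x,y)=(\partial_{c_0}m_2)(x,y)+m_2(c_1x,y)+m_2(x,c_1y)-c_1m_2(x,y).$$
This says that $\mathcal D=\partial_t-\partial_{c_0}+c_1$ is a derivation of the product.

On a vector field $\xi$, the divisor axiom gives $c_1\xi=\partial_\xi c_0$. Hence $\mathcal D\xi=(\partial_t-\mathrm{Lie}_{c_0})\xi$. By (2) and Lemma 2.2, $\int c_1(x)=0$ for all $x$. Therefore
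$$(\partial_t-\partial_{c_0})\,\Theta_t(\xi_1,\dots,\xi_n)=\int\mathcal D(\xi_1\cdots\xi_n)=\sum_j\Theta_t\big(\xi_1,\dots,(\partial_t-\mathrm{Lie}_{c_0})\xi_j,\dots,\xi_n\big).$$
In other words, $(\partial_t-\mathrm{Lie}_{c_0})\Theta_t=0$. Transport along an edge thus matches the forms at its two vertices, and these forms glue to a volume form on $X^\vee$.

Finally, take two sets of choices joined by a semipositive homotopy. Cover a segment $\{q\}\times[0,1]$ by a chain of charts from Proposition 2.3. By flatness, the isomorphism between the two mirrors is, near $q$, the composite of the corresponding edge transports. It therefore preserves the volume form. ∎
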